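\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}
\title{Smooth minimal equatorial fillings in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geq4$ the equator $\Sph^{n-2}\subset\Sph^n$ bounds smoothly embedded non-orientable minimal hypersurfaces of infinitely many topological types. This answers a question of J. Bernstein and D. Ketover. For large $n$ the cones over these hypersurfaces are area-minimizing mod $2$, so the unoriented Plateau problem has isolated boundary singularities in all high dimensions. Letting $n\to\infty$, we obtain embedded non-orientable self-shrinkers in $\R^3$ of unbounded genus whose boundary is a line.
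\end{abstract}
\maketitle

\section{Introduction}

A tangent cone to a minimal hypersurface at a point of its smooth boundary is bounded by a plane of codimension two. Its link is a \emph{minimal equatorial filling}, that is, a minimal hypersurface of $\Sph^n$ with boundary an equator $C=\Sph^{n-2}$. Boundary regularity for the oriented Plateau problem rests on the following result \cite[Theorem 11.1]{HS}:

\begin{thm}[Hardt--Simon (1979)]
Hemispheres are the only embedded orientable minimal equatorial fillings of $\Sph^n$.
\end{thm}

In $\Sph^3$ orientability is necessary. B. Lawson \cite{L} found an embedded minimal M\"obius band spanning a great circle, and M. Guaraco and D. Parise \cite{GP} confirmed B. White's prediction that the cone over it is area-minimizing. J. Bernstein and D. Ketover \cite{BK} constructed fillings of $\Sph^3$ of unbounded genus, answering a question of R. Hardt and H. Rosenberg \cite{HR}. Suspending these surfaces gives fillings of $\Sph^n$ for $n\geq4$, but they are singular. Bernstein and Ketover asked whether there are any others, and in particular:

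\begin{question}[Bernstein--Ketover (2026)]\label{Q}
For $n\geq4$, does $\Sph^n$ contain a smoothly embedded non-orientable minimal equatorial filling?
\end{question}

The examples in $\Sph^3$ exist because their conormal winds around $C$. When $n\geq4$ the conormal of a smooth filling is a map $\Sph^{n-2}\to\Sph^1$, and so it lifts to $\R$. Averaging the lift shows that the symmetry group of any smooth filling also preserves a hemisphere. Thus the equivariant minimization used in \cite{BK} has no obvious counterpart.

Our main result answers Question \ref{Q} in every dimension.

\begin{thm}\label{main}
There is $N_0$ so that for all $n\geq4$ and $N\geq N_0$ there exists a compact, connected, smoothly embedded, non-orientable minimal hypersurface $\Sigma_{n,N}\subset\Sph^n$ with the following properties:
\begin{enumerate}[(i).]
\item $\partial\Sigma_{n,N}=C$.
\item $b_1(\Sigma_{n,N})\geq N$.
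\item $\Sigma_{n,N}$ is invariant under $O(n-2)\times\mathbb{Z}_2$.
\item As $N\to\infty$, $\Sigma_{n,N}$ converges as a varifold to a hemisphere plus twice the great sphere containing it.
\item\label{unif} For a constant $K_N$ independent of $n$, we have $|A|^2\leq K_Nn$, and every point within distance $(K_N\sqrt n)^{-1}$ of $\Sigma_{n,N}$ has a unique nearest point on it.
\end{enumerate}
\end{thm}

The uniformity in item (\ref{unif}) allows us to show that these fillings occur in the Plateau problem.

\begin{thm}\label{minimizing}
For each $N\geq N_0$ there is $n_N$ so that for $n\geq n_N$ the cone over $\Sigma_{n,N}$ is area-minimizing among mod $2$ flat chains.
\end{thm}

\begin{cor}\label{cor}
For every sufficiently large $n$ there is a smooth closed submanifold of codimension two in $\R^{n+1}$ bounding an area-minimizing mod $2$ hypersurface whose singular set is a single boundary point. The number of topological types of smooth links of such singularities tends to infinity with $n$.
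\end{cor}

The product of White's cone with $\R^{n-3}$ is singular along an $(n-3)$-plane, and its singularity is detected by the winding of the conormal. To our knowledge, Corollary \ref{cor} gives the first isolated boundary singularities for $n>3$. We do not obtain an explicit value for $n_N$.

White \cite{W} found a self-shrinking M\"obius band in $\R^3$ bounded by a line, and \cite{BK} asks for examples of higher genus. These appear in the limit $n\to\infty$:

\begin{thm}\label{shrinker}
A line in $\R^3$ bounds properly embedded non-orientable self-shrinkers of arbitrarily large finite genus.
\end{thm}

We now describe the construction. Dividing by $O(n-2)$, as in Hsiang--Lawson \cite{HL}, turns the problem into one about surfaces in a three-dimensional space. Let $H$ be a hemisphere bounded by $C$ and $S$ the great sphere containing it. We place one copy of $S$ slightly above $H$ and one slightly below, and join them along a ring of $m$ necks. Over $S\setminus H$ the necks are catenoids. Over $H$ they are copies of Costa's surface, whose middle end is attached to $H$. The two kinds of necks match the orientations of the outer sheets in opposite ways, so the result is non-orientable.

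The necks have to be balanced, and none of them may touch $C$. As the two kinds have different strengths, no rotational symmetry survives and the positions of all the necks must be determined. We do this with an error much smaller than their spacing. The key point is that a uniform ring is nondegenerate in every dimension, which we deduce from a Riccati comparison. The necks are exponentially small in $m$, so the remaining estimates can afford to lose powers of $m$.

Doublings of minimal surfaces by gluing go back to N. Kapouleas and S.-D. Yang \cite{KY}. Our description of the sheets by singular Jacobi fields, the matching conditions and the form of the area expansion follow the linearized doubling approach of Kapouleas \cite{K} and Kapouleas--McGrath \cite{KM}. See also \cite{Wi} for stackings, \cite{KZ} for a doubling in $\Sph^4$, and \cite{HP} for gluing with Costa-type surfaces. The proof of Theorem \ref{minimizing} adapts G. Lawlor's curvature criterion \cite{Law} to cones with boundary.

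The paper is organized as follows. Section \ref{setup} sets up the equivariant problem. In Section \ref{balancing} we balance the necks, and in Section \ref{mainsection} we prove Theorem \ref{main}. Sections \ref{cones} and \ref{shrinkers} contain the proofs of Theorems \ref{minimizing} and \ref{shrinker}. Section \ref{questions} lists some questions.

\section{The equivariant problem}\label{setup}
\subsection{The orbit space}
Put $d=n-1\geq3$ and $\alpha=d-2$. Until Section \ref{cones} we work in the sphere of radius $\sqrt d$ in $\R^{d-1}\times\R^2\times\R$, with coordinates $(z,x,h)$. Let
\[
S=\{h=0\},\qquad H=S\cap\{x_1\geq0\},\qquad C=\partial H .
\]
All objects are invariant under $O(d-1)$ acting on $z$. Our hypersurfaces and their variations are also invariant under the \emph{mirror} $x_2\mapsto-x_2$.

Radial projection identifies the sphere, minus two poles, with $S\times\R$, and we use the resulting coordinates $(x,h)$ on the orbit space. Where $z\neq0$, an invariant hypersurface is minimal exactly when its quotient is minimal for the metric $\tilde g$ obtained by multiplying the orbit metric by $(|z|/\sqrt d)^\alpha$. Its volume is a constant multiple of the $\tilde g$-area. The map $h\mapsto -h$ is an isometry, and along $h=0$,
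\[
\tilde g=\omega\,(g_S+dh^2),\qquad \omega=(1-|x|^2/d)^{\alpha/2}.
\]
As $d\to\infty$, $\tilde g$ converges smoothly on compact sets to $e^{-(|x|^2+h^2)/2}(dx^2+dh^2)$.

\subsection{Graphs}
Given a function $u$ on $S$, let $U$ be its extension to $\R^{d+1}$ that is homogeneous of degree one. The graph $h=u$ is minimal when
\[
\mathcal M(U):=\Delta U-\frac{D^2U(DU,DU)}{1+|DU|^2}=0,
\]
and its $\tilde g$-area is
\begin{equation}\label{grapharea}
\int(1+u^2/d)^{-(d+1)/2}(1+|DU|^2)^{1/2}\,\omega\,dA_{g_S}.
\end{equation}
The linearization of $\mathcal M$ at $0$ is $Ju=\Delta_Su+u$. Its $O(d-1)$-invariant kernel is spanned by $x_1$ and $x_2$.

Write $\jx=1+|x|$. For $E$ homogeneous of degree $-1$ and $u$ as above, set
\begin{align*}
\|E\|_\cY&=\sup_{X\in S}\jx^{1/2}\|E\|_{C^{0,1/2}(B_1(X))},\\
\|u\|_\cX&=\sup_S\big(\jx^{-1}|U|+|DU|\big)+\|D^2U\|_\cY ,
\end{align*}
where $D^2U$ is measured in the operator norm. The map $u\mapsto\mathcal M(U)-\Delta U$ is smooth from $\cX$ to $\cY$ and cubic at $0$, with bounds independent of $d$. The linear theory is uniform as well. The proof uses the semigroup method for dimension-free Schauder estimates (cf.\ \cite{CD}).

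\begin{lemma}\label{schauder}
If $u$ is $O(d-1)$-invariant and $D_xU=0$ where $x=0$, then $\|u\|_\cX\leq C_0\|\Delta U\|_\cY$, with $C_0$ independent of $d$.
\end{lemma}
\begin{proof}
For bounded $d$ this is Schauder theory, so assume $d\geq20$. Let $E=\Delta U$ have norm one. We write $\lesssim$ for inequalities with absolute constants. Put $s=|X|/\sqrt d$ and $w=s^{-1/2}(s+|x|)^{-1/2}$. By homogeneity, $|E|\lesssim w$ and
\[
|E(Z)-E(Z')|\lesssim\big(|Z-Z'|/s(Z')\big)^{1/2}\big(w(Z)+w(Z')\big).
\]
Let $P_t$ be the heat semigroup, so that $P_tE(X)=\mathbb E\,E(Z)$, where $Z=X+\sqrt{2t}\,\xi$ and $\xi$ is a standard Gaussian. If $X$ is within distance one of $S$, then
\[
\mathbb E\,s(Z)^{-4}\lesssim(1+t)^{-2},\qquad \mathbb E\,w(Z)^2\lesssim(1+t)^{-1/2}\jx^{-1}.
\]
The first bound holds for $t\leq1$ because $|X|^{-4}$ is superharmonic, and for $t\geq1$ because the expectation is largest at $X=0$. The second follows from the first, Cauchy--Schwarz, and Chebyshev's inequality for the $x$-component of $\xi$.

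Let $v$ be a unit vector, and obtain $Z'$ from $Z$ by deleting the $v$-component of $\xi$. The same bounds hold for $Z'$. With $H_k$ the Hermite polynomial,
\[
\partial_v^kP_tE(X)=(2t)^{-k/2}\,\mathbb E\big[H_k(\xi\cdot v)\,(E(Z)-E(Z'))\big].
\]
Hence for $k=1,2,3$,
\begin{equation}\label{heat}
|D^kP_tE(X)|\lesssim t^{-k/2}\min(t^{1/4},t^{-1/4})\,\jx^{-1/2}.
\end{equation}
Now $D^2U=-\int_0^\infty D^2P_tE\,dt$. Splitting the integral at $t=|X-X'|^2$ to compare the values at two points $X,X'$, we get $\|D^2U\|_\cY\lesssim1$.

At $x=0$ the equation $\Delta U=E$ now bounds $\alpha\,\partial_{|z|}U/|z|$, so $|U|+|DU|\lesssim1$ there. Integrating gives $|DU|\lesssim\jx$ on $S$. Finally take $T=\jx^2$ and write
\[
DU=P_T(DU)-\int_0^TDP_tE\,dt .
\]
The integral is bounded by \eqref{heat}. Since $DU$ is homogeneous of degree zero, the first term is $\lesssim\mathbb E\,(1+|x(Z)|/s(Z))\lesssim1$. Thus $|DU|\lesssim1$ and $|U|\lesssim\jx$.
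\end{proof}

\subsection{The Green's function}
Write $x=|x|e^{i\theta}$ and choose $y=y(|x|)$ so that $g_S=|x|^2|d\zeta|^2$ on the quotient, where $\zeta=y+i\theta$. We normalize $y$ so that it tends to $\log|x|$ as $d\to\infty$. Put
\[
\rho=\omega^{1/2}|x|,\qquad\phi=\omega^{1/2}x_1,\qquad\sigma=|x|^2/d,
\]
and
\[
t=\frac{\alpha\sigma}{2(1-\sigma)},\qquad \nu=\frac{3d}{4(d-1)}\in\Big[\frac34,\frac98\Big].
\]
If $f=\omega^{1/2}u$, then $|x|^2\omega^{1/2}Ju=(\Delta_\zeta+W)f$, where
\begin{equation}\label{W}
W=2(d-1)\sigma\,\big(1-(1-\nu)t\big).
\end{equation}

Let $G$ be the kernel, with respect to $\omega\,dA_{g_S}$, of the inverse of $J$ on the orthogonal complement of $x_1,x_2$. Set $\Gamma(\zeta,\zeta')=2\pi\omega^{1/2}(\zeta)\,\omega^{1/2}(\zeta')\,G(\zeta,\zeta')$. For a mirror-symmetric collection of charges $p_j$ at points $\zeta_j$,
\begin{equation}\label{LD}
f=\sum_jp_j\Gamma(\cdot,\zeta_j)+b\phi\quad\text{solves}\quad(\Delta_\zeta+W)f=2\pi\sum_jp_j\delta_{\zeta_j}
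\end{equation}
exactly when $\sum_j p_j\phi(\zeta_j)=0$. We decompose
\[
\Gamma=\sum_{l\in\mathbb Z}\gamma_l(y,y')e^{il(\theta-\theta')}=\Gamma_0+R,\qquad\Gamma_0=\log\Big|2\sinh\frac{\zeta-\zeta'}2\Big| .
\]
By Hadamard's expansion, $R$ is a smooth function plus $\Gamma_0$ times a smooth function that is $O(|\zeta-\zeta'|^2)$.

We allow the value $d=\infty$, for which $J=\Delta-x\cdot\nabla+1$ acts on functions of polynomial growth on $\R^2$. Its kernel is again spanned by $x_1,x_2$. By Lemma \ref{schauder} and local elliptic estimates, the Green's functions converge as $d\to\infty$ to the one for $d=\infty$. Thus $d$ ranges over a compact set. \emph{All constants and all terms $o(1)$ below are uniform in $d$.}

\subsection{The necks}
We use the catenoid and Costa's surface \cite{Co}, which is embedded \cite{HM} and has genus one and three ends. Center each at the origin with vertical axis. After scaling, the top and bottom ends are graphs of $\pm\log(\kappa r)+O(r^{-1})$, where $\kappa=2$ for the catenoid and $\kappa=\kappa_*$ for Costa's surface. The middle end of Costa's surface is the graph of a function that is $O(r^{-1})$. We label the ends by $+,0,-$.

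The bounded Jacobi fields of the catenoid come from translations. By S. Nayatani \cite{N1,N2}, those of Costa's surface come from translations and the rotation about its axis. We call the fields coming from horizontal translations and from this rotation \emph{decaying}, since they tend to zero on every end.

Consider Jacobi fields whose vertical displacement on the end $e$ is $A_e\log r+B_e+o(1)$. The Jacobi equation extends to the conformal compactification of the neck. By the Fredholm alternative there, $(A_e)$ can be any vector with sum zero, and it determines $(B_e)$ up to a common constant. Green's identity against the dilation field then shows that the pairs $(A,B)$ which occur are the solutions of
\begin{equation}\label{neckrel}
\begin{gathered}
A_++A_0+A_-=0,\qquad B_+-B_-=(\log\kappa-1)(A_+-A_-),\\
B_++B_--2B_0=k_*A_0,
\end{gathered}
\end{equation}
for some constant $k_*$. For the catenoid, $A_0=0$ and the last equation is absent.

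\section{Balancing the necks}\label{balancing}
\subsection{The radius of the ring}
For $l\geq0$, the equation $f''+(W-l^2)f=0$ has an inner solution, for which $\omega^{-1/2}fe^{il\theta}$ is smooth at $x=0$, and an outer solution, for which it is smooth at $z=0$. Let $P_l^{in}$ and $P_l^{out}$ be their logarithmic derivatives, and put $\Lambda_l=P_l^{in}-P_l^{out}$.

\begin{lemma}\label{radius}
There is $y_0$ so that for $l=0$ the inner solution is positive for $y\leq y_0$ and the outer solution is positive for $y\geq y_0$, and so that at $y_0$ we have $P_0^{out}=-P_0^{in}=:a>0$ and
\begin{equation}\label{nonres}
\Lambda_0<\Lambda_1=0<2W/a<\Lambda_2<\Lambda_3<\cdots.
\end{equation}
\end{lemma}
\begin{proof}
As a function of $\sigma$, a radial solution of $Ju=0$ satisfies
\begin{equation}\label{radial}
4\sigma(1-\sigma)u''+(4-2(d+1)\sigma)u'+du=0 .
\end{equation}
Both $u^{in}$ and $u^{out}$ have zeros. Otherwise $J$ would have a positive solution off a set of capacity zero, whereas $J1>0$. Let $\sigma_{in}$ be the first zero of $u^{in}$ and $\sigma_{out}$ the last zero of $u^{out}$. Then $\sigma_{out}<\sigma_{in}$, because the second radial eigenvalue of $-\Delta_S$ is $2+2/d>1$. On $(\sigma_{out},\sigma_{in})$ the function $P^{in}_0+P^{out}_0$ runs from $+\infty$ to $-\infty$, and we let $y_0$ be one of its zeros. The same applies when $d=\infty$, so any sequence of these radii subconverges to such a radius for $d=\infty$.

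All coefficients after the first in the series $u^{in}=1-\frac d4\sigma-\cdots$ are negative. Hence $a>0$ and $\sigma_{in}<4/d$. The latter gives $(1-\nu)t\leq\frac12$ at $y_0$, so $W>0$. Both sides of $y_0$ are strictly stable, so $\Lambda_l$ is the minimum of $\int f'^2+(l^2-W)f^2$ subject to $f(y_0)=1$. It therefore increases strictly with $l$. The kernel element $x_1$ gives $\Lambda_1=0$. It remains to show $a\Lambda_2>2W$.

For a solution of \eqref{radial} put $Q=4(1-\sigma)u'/u$. Then
\begin{equation}\label{riccati}
\begin{gathered}
\partial_y\log(\omega^{1/2}u)=\frac{\sigma(Q-\alpha)}{2\sqrt{1-\sigma}},\\
4(1-\sigma)Q'=-Q^2+2(d-1)Q+4d-\frac{4(Q+d)}\sigma .
\end{gathered}
\end{equation}
Differentiating \eqref{radial} shows that $u_2=du+4(1-\sigma)u'=(d+Q)u$ solves the equation for $l=2$, and $u_2$ is inner or outer when $u$ is. By \eqref{riccati},
\begin{equation}\label{u2}
4(1-\sigma)\frac{u_2'}{u_2}=3d-2-\frac4\sigma-\frac{3d\alpha}{Q+d}.
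\end{equation}
Write $Q^{in}=\alpha-2(d-1)F$. As a function of $t$, $F$ satisfies $F(0)=1$ and
\begin{equation}\label{Fode}
\Big(1+\frac{2t}\alpha\Big)F'+\frac{F-1}t=\nu+F^2-1+\frac{F(F-1)}\alpha ,
\end{equation}
so $F>1$ for $t>0$. At $y_0$ we have $Q^{out}=\alpha+2(d-1)F$, and \eqref{u2} gives
\[
a\Lambda_2=4(d-1)\sigma\,\frac{\nu tF^2}{F^2-1}.
\]
Comparing with \eqref{W}, we must prove that
\begin{equation}\label{goal}
(1-t)F^2<1-(1-\nu)t .
\end{equation}

This is clear if $t\geq1$. For $0<t<1$ put $k=(1-t)^{-1}$, and let $\bar F=(1+\nu(k-1))^{1/2}$ be the value giving equality in \eqref{goal}. Substituting $\bar F$ in \eqref{Fode}, the left side minus the right side is
\[
\frac{\nu k}{2\bar F(\bar F+1)}\big(k(\bar F+1)-2\bar F^2\big)+\frac{\bar F-1}{\alpha\bar F}\big(k(\bar F+1)-\bar F^2\big).
\]
This is positive, because $\nu\leq9/8$ and
\[
k(\bar F+1)-2\bar F^2=(\bar F-1)\big(\nu^{-1}(\bar F+1)^2-2\bar F-1\big)>0 .
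\]
So $\bar F$ is a strict supersolution with $\bar F(0)=1$. An integrating factor comparable to $t$ near $0$ shows that $F<\bar F$, which is \eqref{goal}. For $d=\infty$ the same formulas hold with $1/\alpha=0$ and $(d-1)\sigma=|x|^2$.
\end{proof}

For $|l|\neq1$ we have $\gamma_l(y_0,y_0)=-1/\Lambda_{|l|}$. Thus
\begin{equation}\label{signs}
\gamma:=\gamma_0(y_0,y_0)=\frac1{2a}>0,\qquad\gamma_l(y_0,y_0)<0\ \text{ for }|l|\geq2 .
\end{equation}

\subsection{The positions of the necks}
Let $m$ be even, and let $\zeta_j^0=y_0+i\theta^0_j$ with $\theta_j^0=(2j-1)\pi/m$ and $j\in\mathbb Z/m$. Put $\delta=\log(\kappa_*/2)$. As $m$ ranges over $\{4N,4N+2\}$ and $j_0$ over $\mathbb Z$, the number $2j_0-m/2$ takes every integer value. We can therefore choose $m$ and $j_0$ with
\begin{equation}\label{choice}
\Big|2j_0-\frac m2-\frac\delta{4\gamma}\Big|\leq\frac12 .
\end{equation}
Let $\cJ=\{j:|\theta_j^0|<2\pi j_0/m\}$. The necks with $j\in\cJ$ will be Costa surfaces, so we set $\kappa_j=\kappa_*$ for these and $\kappa_j=2$ for the rest.

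We always assume that $N$ is large. We write $\cO(f)$ for a quantity bounded by $m^Kf$, with $K$ independent of $m$ and $d$.

Given sizes $p_j$ and positions $\zeta_j$, put $\rho_j=\rho(\zeta_j)$, $\phi_j=\phi(\zeta_j)$, $\Gamma_{ij}=\Gamma(\zeta_i,\zeta_j)$ for $i\neq j$, and $\Gamma_{jj}=R(\zeta_j,\zeta_j)$. On mirror-symmetric configurations define
\[
\cE(p,\zeta,b)=\sum_jp_j^2\Big(\log\frac{\kappa_j\rho_j}{p_j}+\frac12\Big)-\sum_{i,j}p_ip_j\Gamma_{ij}-2b\sum_jp_j\phi_j .
\]
The equations $\partial_p\cE=0$ and $\partial_b\cE=0$ are the \emph{matching conditions}
\begin{equation}\label{match}
\sum_ip_i\Gamma_{ij}+b\phi_j=p_j\log\frac{\kappa_j\rho_j}{p_j},\qquad\sum_jp_j\phi_j=0 .
\end{equation}

\begin{prop}\label{ring}
The function $\cE$ has a critical point $(p^*,\zeta^*,b^*)$ with the following properties, for some $\tau$ with $\log(1/\tau)=(\gamma+o(1))m$ and some $c>0$:
\begin{enumerate}[(a)]
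\item $p^*_j=(1+o(1))\tau$ and $b^*=o(m\tau)$.
\item $\zeta^*_j=\zeta_j^0+o(1)$ and $|\zeta^*_i-\zeta^*_j|=(1+o(1))|\zeta^0_i-\zeta^0_j|$.
\item $x_1(\zeta^*_j)\geq c/m$ for $j\in\cJ$, and $x_1(\zeta^*_j)\leq-c/m$ for $j\notin\cJ$.
\item The Hessian of $\tau^{-2}\cE$ in the variables $(p/\tau,\zeta,b/\tau)$ has inverse $\cO(1)$.
\end{enumerate}
\end{prop}
\begin{proof}
Write
\[
\tau=e^{-m(\gamma+\lambda)},\quad p_j=\tau(1+q_j),\quad\zeta_j=\zeta_j^0+\xi_j+i\eta_j,\quad b=m\tau\beta ,
\]
where $\sum q_j=0$. Under the mirror, $q$ and $\xi$ are even and $\eta$ is odd. The equations for a critical point become
\begin{equation}\label{system}
\begin{aligned}
&\frac1m\sum_i(1+q_i)\Gamma_{ij}+\beta\phi_j-(1+q_j)\Big(\gamma+\lambda+\frac1m\log\frac{\kappa_j\rho_j}{1+q_j}\Big)=0,\\
&\frac1m\sum_{i\neq j}(1+q_i)\nabla\Gamma(\zeta_j,\zeta_i)+\beta\nabla\phi(\zeta_j)+\frac{1+q_j}m\,V(\zeta_j)=0,\\
&\frac1m\sum_j(1+q_j)\phi_j=0,
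\end{aligned}
\end{equation}
where $\nabla$ acts on the first variable and $V$ is a smooth radial vector field.

We expand sequences in the modes $e^{il\theta_j^0}$ with $|l|\leq m/2$, and set $\|v\|_s^2=\sum(1+l^2)^s|\hat v_l|^2$. The unknowns are measured by $\|q\|_0+\|\xi\|_1+\|\eta\|_1+|\lambda|+|\beta|$, and the equations by $\|\cdot\|_0$.

\smallskip\noindent\emph{Step 1: The residual.}
Set all unknowns equal to zero. The sums in \eqref{system} are then Riemann sums. The mean of the one-sided derivatives of $\gamma_0(\cdot,y_0)$ at $y_0$ vanishes by Lemma \ref{radius}. So the residual consists of terms of mode $0$ and size $O(m^{-1}\log m)$, together with $-\frac\delta m\mathbf 1_\cJ$ in the first equation.

\smallskip\noindent\emph{Step 2: The linearization.}
Discard from the derivative of \eqref{system} at zero the terms with an explicit factor $1/m$ and no sum, which have norm $O(1/m)$. The remaining operator $\mathcal A_m$ preserves Fourier modes. We claim that $\mathcal A_m^{-1}$ is uniformly bounded.

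The kernel $\Gamma_0$ contributes through the identity
\[
\frac1m\sum_{k=1}^{m-1}\frac{1-e^{2\pi ikl/m}}{4\sin^2(\pi k/m)}=\frac{|l|}2\Big(1-\frac{|l|}m\Big).
\]
This multiplier is the coefficient of $\xi$ in the $y$-component of the second equation, and its negative is the coefficient of $\eta$ in the $\theta$-component. All other contributions are bounded. Indeed, they come from the discrete Hilbert transform, whose multiplier has modulus $\frac12(1-2|l|/m)$, and from kernels with at most logarithmic singularities. The coefficient of $q$ in the first equation is $-\gamma$ plus a Fourier coefficient of $\Gamma_{ij}$, which is small for large $|l|$. Eliminating $q$ proves the claim for $|l|\geq l_0$, with $l_0$ fixed.

For fixed $l\geq0$ the blocks of $\mathcal A_m$ converge as $m\to\infty$. To describe the limit, let
\[
w(y)=(q-il\eta)\,\gamma_l(y,y_0)+\xi\,\partial_{y'}\gamma_l(y,y_0),
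\]
to which we add the radial profile of $\beta\phi$ when $l=1$. Let $\bar w$ and $\bar w'$ be the means of the one-sided limits of $w$ and $w'$ at $y_0$. The limiting block is
\begin{equation}\label{limitblock}
\big(\ \bar w-\gamma q-\lambda,\qquad\bar w'-\gamma W\xi,\qquad il\bar w\ \big),
\end{equation}
where $\lambda$ occurs only for $l=0$. For the $\Gamma_0$ part this follows from the multipliers above, and for the $R$ part from the convergence of Riemann sums. The term $-\gamma W\xi$ is $\xi\,\partial_y^2\gamma_0$, and comes from moving the point $\zeta_j$.

When $l=1$ there is also the linearization of the last equation in \eqref{system}. It says that $w$ solves $w''+(W-1)w=0$ away from $y_0$, as it does automatically for the other modes. Across $y_0$, $w$ jumps by $-\xi$ and $w'$ jumps by $q-il\eta$.

Consider an element of the kernel of the limiting block. If $l\geq1$ then $\bar w=0$, and so $q=0$. If $l=0$ then $q=\eta=0$ by our normalizations, $\bar w=0$ by the choice of $y_0$, and so $\lambda=0$. In both cases $w(y_0\mp)=\pm\xi/2$, whence $\bar w'=\Lambda_l\xi/4$ and
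\[
(\Lambda_l-2W/a)\,\xi=0 .
\]
By \eqref{nonres}, $\xi=0$. Then $w=0$, and so $\eta=\beta=0$. The blocks are square, so the claim follows.

\smallskip\noindent\emph{Step 3: Solving the system.}
Consider a ball of radius $C_1m^{-1}\log m$ in the space of unknowns. In this ball, $|q_j|$ and the relative changes in the differences $\zeta_i-\zeta_j$ are at most a constant times $\epsilon=m^{-1/2}\log m$. Write $\theta_{ij}$ for the angular distance between $\zeta_i^0$ and $\zeta_j^0$. Then $\nabla\Gamma_0$ changes by $O(\epsilon/\theta_{ij})$ and $(1+q_i)\nabla^2\Gamma_0$ changes by $O(\epsilon/\theta_{ij}^2)$.

In the derivative of \eqref{system}, the second of these kernels acts on differences $v_i-v_j$, and $\|v_{\cdot+k}-v\|_0\leq 2\pi|k|m^{-1}\|v\|_1$. The terms involving $R$ are smaller, since $\nabla^3R=O(1/\theta_{ij})$. Summing over $i-j$ shows that throughout the ball the derivative differs from $\mathcal A_m$ by $O(\epsilon\log m)$.

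The contraction principle gives a solution, which differs from the solution of the linear problem by $o(1/m)$. This proves (a), (b) and (d).

\smallskip\noindent\emph{Step 4: Avoiding $C$.}
The part of the residual of mode $0$ does not affect $\eta$ in the linear problem. For $l\neq0$, solving \eqref{limitblock} with the residual $-\frac\delta m\mathbf 1_\cJ$ gives $w=0$, $\xi=0$ and $il\eta=q=-\frac{\delta}{m\gamma}(\widehat{\mathbf 1}_\cJ)_l$. The modes $|l|>l_1$ contribute $O(l_1^{-1/2}m^{-1})$ to $\sup|\eta|$, by Step 2. Therefore, uniformly in $j$,
\[
m\eta_j=-\frac\delta\gamma\int_0^{\theta_j^0}\Big(\mathbf 1_{\{\cos\theta>0\}}-\frac12\Big)d\theta+o(1).
\]
At the end of the arc $\cJ$, the last Costa neck and the first catenoid thus have angles
\[
\frac\pi2+\frac\pi m\Big(2j_0-\frac m2-\frac\delta{4\gamma}\mp1+o(1)\Big).
\]
Now (c) follows from \eqref{choice} and (b).
\end{proof}

For $i,j\in\cJ$ let $\Gamma^{odd}_{ij}=\Gamma_{ij}-\Gamma(\zeta_i,\tilde\zeta_j)$, where $\tilde\zeta_j$ is the reflection of $\zeta_j$ in $\{x_1=0\}$. Let $D$ be the diagonal matrix with entries $\log(\kappa_j\rho_j/p_j)$, and write $\phi$ also for the vector $(\phi_j)$.

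\begin{lemma}\label{matrices}
Suppose $(p,\zeta,b)$ satisfies \eqref{match} and items (a)--(c) of Proposition \ref{ring}, and fix $k\in\R$. Let $M$ be either $\Gamma-D+I$, or the matrix $\Gamma+2\Gamma^{odd}-3D+kI$ indexed by $\cJ$. Then on mirror-symmetric vectors the map $(s,b')\mapsto(Ms+b'\phi,\ s\cdot\phi)$ has inverse $\cO(1)$.
\end{lemma}
\begin{proof}
It suffices to bound the inverse of the compression of $M$ to $\phi^\perp$. Regarded as step functions, $\Gamma_{ij}$ and $\Gamma^{odd}_{ij}$ converge in $L^2$ to the corresponding kernels on the circle $y=y_0$ and on its right half. By \eqref{signs}, for symmetric $s\perp\phi$,
\[
s\cdot\Gamma s\leq\gamma\Big(\sum s_j\Big)^2+o(m)|s|^2,\qquad s\cdot\Gamma^{odd}s\leq o(m)|s|^2 .
\]
The second bound uses that the odd extension of a symmetric function has only odd modes. Since $D=(\gamma+o(1))mI$, the second matrix is at most $-\gamma m$ on $\phi^\perp$.

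The compression of $\Gamma-D$ is at most $-\gamma m/2$ on the hyperplane $\sum s_j=0$. By \eqref{match}, it annihilates $p$. So the compression of $\Gamma-D+I$ has the simple eigenvalue $1$, and its other eigenvalues are at most $1-\gamma m/2$.
\end{proof}

The first matrix is the linearization of \eqref{match} in $p$. Hence for $\zeta$ in a ball $\mathcal B$ about $\zeta^*$, of radius a negative power of $m$, we can solve \eqref{match} for $p(\zeta)$ and $b(\zeta)$. Their derivatives of each order are $\cO(\tau)$, and (a)--(c) continue to hold. On this solution $\cE=\frac12\sum p_j^2$. Taking a Schur complement in (d), we conclude:
\begin{equation}\label{reduced}
\tau^{-2}\sum_jp_j(\zeta)^2\ \text{ is critical at }\zeta^*,\text{ and its Hessian has inverse }\cO(1).
\end{equation}

\section{Proof of Theorem \ref{main}}\label{mainsection}
\subsection{The initial surfaces}
The parameters are $\zeta\in\mathcal B$ and one angle $\psi_j$ for each mirror pair of Costa necks. Let $f$ be given by \eqref{LD}, with $p=p(\zeta)$ and $b=b(\zeta)$. Near $\zeta_j$ we use the coordinates
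\[
Y=\big(\rho_j(\zeta-\zeta_j),\ \omega^{1/2}h\big)\in\mathbb C\times\R,
\]
where now $\zeta$ denotes the variable point. In these coordinates $\tilde g$ is Euclidean at the origin and invariant under the reflection of $Y_3$. Let $r=\rho_j|\zeta-\zeta_j|$. By \eqref{match},
\begin{equation}\label{fexp}
f=p_j\log(\kappa_jr/p_j)+\cO(\tau r)\qquad\text{for }r\leq c/m .
\end{equation}

Put $r_0=\tau^{3/4}$, $r_1=\tau^{1/2}$ and $r_2=\tau^{1/4}$. Let $\chi_k$ be a radial cutoff equal to $1$ for $r\leq r_k$ and to $0$ for $r\geq2r_k$. Define the surface $\Sigma_0=\Sigma_0(\zeta,\psi)$ as follows.
\begin{itemize}
\item Where $r\geq2r_1$ for every neck, it consists of three \emph{sheets}: the graphs $\omega^{1/2}h=\pm f$ over $S$, and $H$.
\item Where $r\leq r_1$, it is a catenoid scaled by $p_j$ if $j\notin\cJ$. If $j\in\cJ$ it is Costa's surface, scaled by $p_j$ and rotated through $\psi_j$. Mirror necks are mirror images.
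\item In between, we interpolate between the graphs using $\chi_1$.
\end{itemize}
By Proposition \ref{ring}(c), the catenoids miss $H$ and all necks miss $C$.

To see that $\Sigma_0$ is embedded we bound $f$ from below. On a fixed annulus about the ring, comparing the sum in \eqref{LD} with an integral gives
\[
\frac f{m\tau}=\gamma_0(y,y_0)+\frac{1+o(1)}m\log r+o(1),
\]
where $r$ refers to the nearest neck. This is bounded below by a positive constant when $r\geq r_1$. On the two sides of the annulus, the maximum principle bounds $\omega^{-1/2}f$ from below by multiples of $u^{in}$ and $u^{out}$. Since $J|x|>0$, it also bounds $u^{out}$ from below by a multiple of $|x|$. Hence
\begin{equation}\label{sep}
\omega^{-1/2}f\geq c\tau\jx\qquad\text{wherever }r\geq r_1 .
\end{equation}

\subsection{Norms and the initial error}
Fix a line field transverse to $\Sigma_0$. We take it to be normal on the \emph{cores} $r\leq R_0p_j$ and vertical for $r\geq2R_0p_j$, where $R_0$ is a large constant. A \emph{variation} is a mirror-symmetric section $v$ of this line field that vanishes on $C$. Adding $v$ in coordinates gives a surface $\Sigma_v$. Sections over $H$ are always understood to extend oddly across $C$.

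Let $\cH(v)$ be the section whose normal component is the mean curvature of $\Sigma_v$. We multiply it by a positive factor, equal to $1$ near the ring, so that outside a fixed annulus it is $\mathcal M(U)\partial_h$.

Extend $r$ to a weight on $\Sigma_0$ comparable to the distance to the nearest neck, truncated to lie between $\tau$ and $1$. Over the annulus, let $\|v\|$ be the supremum of the scale-invariant $C^{2,1/2}$ norms of $v$ on balls of radius comparable to $r$. For a right-hand side $E$, let $\|E\|'$ be the supremum of $r^2$ times the scale-invariant $C^{0,1/2}$ norms. Outside a smaller annulus we add the norms $\cX$ and $\cY$, respectively.

To differentiate in the parameters $(\zeta,\psi)$, we identify nearby initial surfaces. We translate the discs $r\leq c/m$ with their centers. We dilate and rotate each core with its model, and cut this motion off where $r$ is comparable to $\tau$. In the scale-invariant norms a derivative in the parameters then costs a factor $\cO(1)$. As \eqref{match} holds identically on $\mathcal B$, the expansion \eqref{fexp} and those of the model ends may be differentiated. Thus the estimates in the next lemma also hold for derivatives in the parameters.

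\begin{lemma}\label{initial}
We have $\|\cH(0)\|'=\cO(\tau^{3/2})$ and, with areas taken in $\tilde g$,
\[
|\Sigma_0|=2|S|+|H|-\pi\sum_jp_j^2+\cO(\tau^{5/2}).
\]
\end{lemma}
\begin{proof}
On the sheets the linearized equation holds exactly, so $r^2\cH(0)=\cO(\tau^2/r)$ near the ring. Away from the ring the error is cubic in $\tau$. For $r_1\leq r\leq2r_1$ the two graphs being joined differ by $\cO(\tau r+\tau^2/r)=\cO(\tau^{3/2})$. The model necks are minimal for the Euclidean metric, and $\{Y_3=0\}$ is totally geodesic for $\tilde g$. So for $r\leq r_1$ we have $r^2\cH(0)=\cO(\tau r)$. This proves the first estimate.

Next cut the surface at $r=r_1$, and put $L_j=\log(\kappa_jr_1/p_j)$. The interpolation changes the area by $\cO(\tau^{5/2})$. By \eqref{grapharea}, \eqref{fexp} and integration by parts, each outer sheet has area exceeding that of its projection by
\[
\frac12\int\big(|\nabla f|^2-Wf^2\big)+\cO(\tau^3)=-\pi\sum_jp_j^2L_j+\cO(\tau^{5/2}).
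\]
The Euclidean area of a neck is half the flux of the position vector through its boundary. Each catenoidal end contributes $\pi r_1^2+\pi p_j^2(L_j-\frac12)$ and a middle end contributes $\pi r_1^2$, up to $\cO(\tau^{5/2})$. As $\tilde g$ is even in $Y_3$, passing from the Euclidean metric to $\tilde g$ changes the excess of the neck over the flat discs by $\cO(\tau^2r_1)$. Adding these terms gives the second estimate.
\end{proof}

\subsection{The linearized equation}
On each model neck choose normal fields supported in the core and $L^2$-dual to the decaying Jacobi fields. Transplant them to $\Sigma_0$ with a factor $p_j^{-2}$, and add each to its mirror image. Also fix a symmetric bump $w_\infty\geq0$ on the top sheet, supported in $\{x_1>0\}$ away from the ring. Denote all these fields by $w_i$. There is one for each real parameter in $(\zeta,\psi)$, together with $w_\infty$. Let $\mathcal L$ be the derivative of $\cH$ at $0$.

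\begin{lemma}\label{linear}
The map $(v,\mu)\mapsto\big(\mathcal Lv-\sum\mu_iw_i,\ (\int v\cdot w_i)_i\big)$ is an isomorphism whose inverse is $\cO(1)$.
\end{lemma}
\begin{proof}
The map is Fredholm of index zero. So it suffices to construct a right inverse of norm $\cO(1)$ up to an error of norm $\cO(\tau^{1/4})$. Let $E$ and the prescribed values of $\int v\cdot w_i$ have size at most one. On ends and sheets we identify a section with its $Y_3$-component.

\smallskip\noindent\emph{The necks.}
Transplant $\chi_1E$ to the model neck, and choose the $\mu_i$ so that $\chi_1E+\sum\mu_iw_i$ is orthogonal to the decaying Jacobi fields. Allowing a logarithmic pole on the top end removes the obstruction coming from the vertical translation. We may then solve the Jacobi equation on the compactified model using its Green's function.

The right side has total mass $O(\log(1/\tau))=\cO(1)$ and vanishes for $r\geq2r_1$. So the solution $v^{in}$ is $\cO(1)$ for $r\leq2r_2$, and on each end
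\begin{equation}\label{inner}
v^{in}=A_e\log(r/p_j)+\hat B_e+\cO(r_1/r)\qquad\text{for }4r_1\leq r\leq 2r_2 .
\end{equation}
By adding Jacobi fields we can realize any $(A,\hat B)$ satisfying \eqref{neckrel} with certain inhomogeneous terms of size $\cO(1)$. By adding decaying Jacobi fields we can prescribe the integrals $\int v^{in}\cdot w_i$ on the core.

\smallskip\noindent\emph{The sheets.}
On each of the three flat sheets, apply the Green's operator to the remaining part of $E$, adding $\mu_\infty w_\infty$ on the top sheet. Then add $\sum_jA_{e,j}\Gamma(\cdot,\zeta_j)+b_e\phi$. On $H$ we use the odd reflection of these terms. The result $v^{out}$ solves the Jacobi equation away from the necks provided that each of the three numbers $\sum_jA_{e,j}\phi_j$ takes a certain value. These values are $\cO(1)$, apart from a fixed nonzero multiple of $\mu_\infty$ when $e=+$.

Suppose the coefficients are $\cO(1)$. By Lemma \ref{schauder} and the local form of $\Gamma$, $v^{out}$ has norm $\cO(1)$ on $\{r\geq r_0\}$, and
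\begin{equation}\label{outer}
v^{out}=A_{e,j}\log|\zeta-\zeta_j|+B_{e,j}+\cO(r/r_1)\qquad\text{for }r_0\leq r\leq r_1/2 .
\end{equation}
Up to known terms of size $\cO(1)$, we have $B_\pm=\Gamma A_\pm+b_\pm\phi$ and $B_0=\Gamma^{odd}A_0+b_0\phi$.

\smallskip\noindent\emph{Matching.}
We require that the leading parts of \eqref{inner} and \eqref{outer} be the same function $\ell$. That is, the coefficients $A$ agree and $B=\hat B+A\log(\rho_j/p_j)$. The first relation in \eqref{neckrel} determines $A_++A_0+A_-$ at each neck. The sum of the three solvability conditions then determines $\mu_\infty$. The second relation becomes
\[
(\Gamma-D+I)(A_+-A_-)+(b_+-b_-)\phi=\text{known},
\]
with $(A_+-A_-)\cdot\phi$ known. The third becomes, on $\cJ$,
\[
\big(\Gamma+2\Gamma^{odd}-3D+(k_*+3\log\kappa_*)I\big)A_0-(b_++b_--2b_0)\phi=\text{known},
\]
with $A_0\cdot\phi$ known. Lemma \ref{matrices} solves both systems with bounds $\cO(1)$. We may still add a common constant to $b_+,b_0,b_-$, and we use it to prescribe $\int v^{out}\cdot w_\infty$.

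Now let $v=v^{in}$ for $r\leq r_0$, let $v=v^{out}$ for $r\geq2r_2$, and in between let
\[
v=\ell+\chi_2(v^{in}-\ell)+(1-\chi_0)(v^{out}-\ell).
\]
By \eqref{inner} and \eqref{outer}, the terms in which a derivative falls on a cutoff are $\cO(\tau^{1/4})$. In our norms, $\mathcal L$ differs from the operator of the model neck by $\cO(\tau^{1/4})$ on $\{r\leq2r_2\}$. It differs from the operator of the flat sheets by $\cO(\tau^{1/4})$ on $\{r\geq r_0\}$. On the overlap $\ell$ is harmonic. Hence the total error is $\cO(\tau^{1/4})$.
\end{proof}

\subsection{The nonlinear equation}
For $\|v\|\leq\tau^{5/4}$, scaling shows that the second derivative of $\cH$ is $\cO(\tau^{-1})$. By Lemmas \ref{initial} and \ref{linear} and the contraction principle, there is a unique $v=v(\zeta,\psi)$ in this ball with
\begin{equation}\label{projected}
\cH(v)=\sum_i\mu_iw_i,\qquad\int v\cdot w_i=0 ,
\end{equation}
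and $\|v\|+|\mu|=\cO(\tau^{3/2})$. The solution is smooth in the parameters. Differentiating \eqref{projected} and applying Lemma \ref{linear} gives the same bound for its first two derivatives.

Along the path $\Sigma_{sv}$, $0\leq s\leq1$, we have $\|\cH(sv)\|'=\cO(\tau^{3/2})$. The integral of $r^{-2}$ near the ring is $\cO(1)$, and the moments of $\omega$ are bounded uniformly in $d$. So the first variation formula gives $|\Sigma_v|-|\Sigma_0|=\cO(\tau^3)$. Therefore
\begin{equation}\label{area}
|\Sigma_{v(\zeta,\psi)}|=2|S|+|H|-\pi\sum_jp_j(\zeta)^2+\cO(\tau^{5/2})
\end{equation}
in $C^2$, as a function of $(\zeta,\psi)$.

By \eqref{reduced} and \eqref{area}, for each $\psi$ the area has a unique critical point $\zeta(\psi)$ near $\zeta^*$, and it depends smoothly on $\psi$. The angles $\psi$ range over a torus. Maximizing over this torus, we obtain a critical point of the area in $(\zeta,\psi)$. Let $\Sigma$ be the corresponding surface.

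We claim that $\mu=0$. The mean curvature of $\Sigma$ is $L^2$-orthogonal to the variation field of each parameter. It is also orthogonal to the Killing field of the rotation of the $(x_1,h)$-plane, which fixes $C$. These relations form a square linear system for $\mu$.

Normalize the field of a position parameter by dividing by $\rho_j$, and the field of $\psi_j$ by dividing by $p_j$. Up to $\cO(\tau^{1/2})$, each such field is the corresponding decaying Jacobi field on its own pair of cores, and vanishes on the other cores and on the support of $w_\infty$. The Killing field has pairing $\cO(1)$ with every $w_i$, and its pairing with $w_\infty$ is bounded away from zero. Up to errors $\cO(\tau^{1/2})$, the system is therefore triangular with inverse $\cO(1)$. Thus $\mu=0$ and $\Sigma$ is minimal.

\subsection{Topology and uniform bounds}
Let $\Sigma_{n,N}$ be the hypersurface determined by $\Sigma$, rescaled to lie in the unit sphere. Near $z=0$ it consists of $C^{2,1/2}$ graphs over $S$ or $H$, so it is smooth there too. It is embedded by \eqref{sep}, since $\|v\|=\cO(\tau^{3/2})$. Its boundary is $C$, and items (iii) and (iv) are clear from the construction and \eqref{area}.

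A unit normal continued through a catenoid points up on one outer sheet and down on the other. Continued through Costa's surface, it points the same way on both. Thus $\Sigma$ is one-sided and $\Sigma_{n,N}$ is non-orientable.

The quotient $\Sigma$ is made from three discs. Each catenoid lowers the Euler characteristic by $2$, and each Costa neck lowers it by $6$. So
\begin{equation}\label{betti}
b_1(\Sigma)=2m+4|\cJ|-2\geq N .
\end{equation}
The quotient map has the continuous section $z=|z|e_1$, which gives item (ii).

Finally fix $N$ and work again in the sphere of radius $\sqrt d$. The scale $\tau$ is bounded below independently of $d$. Near the ring, the quotient surfaces are uniformly embedded and uniformly bounded in $C^{2,1/2}$. Elsewhere the hypersurface consists of three graphs with $|DU|+|D^2U|$ bounded, separated as in \eqref{sep}.

Hence the principal curvatures are bounded independently of $d$. Moreover, any two points closer than a fixed distance lie in a single graph, with bounded second derivatives, over a ball or a half-ball. By Federer's criterion \cite[Theorem 4.18]{F}, the reach is bounded below independently of $d$. At least $d-2$ of the principal curvatures coincide, and the sum of all of them is zero, so $|A|^2$ is also bounded independently of $d$. Rescaling gives item (\ref{unif}) and completes the proof of Theorem \ref{main}. \qed

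\section{Area-minimizing cones}\label{cones}
We now return to the unit sphere.

\begin{proof}[Proof of Theorem \ref{minimizing}]
Let $\Sigma=\Sigma_{n,N}$, let $\mathcal C$ be the cone over $\Sigma$, and let $P=\partial\mathcal C$. Put $\theta_0=4/n$. For $q\in\Sph^n$ let $\theta(q)$ be the distance from $q$ to $\Sigma$. By item (\ref{unif}), if $n$ is large then the nearest point $\pi(q)$ is a Lipschitz function of $q$ on $\{\theta\leq\theta_0\}$. Following \cite{Law}, define a retraction $\Pi:\R^{n+1}\to\mathcal C$ by
\[
\Pi(tq)=t\,F(\theta(q))^{1/n}\,\pi(q),\qquad F(\theta)=\max(1-\theta^2/\theta_0^2,\,0),
\]
with $\Pi(tq)=0$ when $\theta(q)\geq\theta_0$.

Points with $\theta\geq\theta_0$ or with $\pi(q)\in C$ are mapped into $P$, which has dimension $n-1$. At the remaining points $\Pi$ is smooth, and its Jacobian on any $n$-plane is at most
\[
\frac{\big(F^2+n^{-2}F'^2\big)^{1/2}}{\prod_i(\cos\theta-\kappa_i\sin\theta)},
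\]
where the $\kappa_i$ are the principal curvatures of $\Sigma$ at $\pi(q)$ in the direction of $q$. Put $s=\theta^2/\theta_0^2$. The square of the numerator is $(1-s)^2+s/4\leq1-3s/4$. Since $\sum\kappa_i=0$ and $\sum\kappa_i^2\leq K_Nn$, for large $n$ the square of the denominator is at least
\[
1-c_0(K_N+1)n\theta^2=1-16c_0(K_N+1)s/n,
\]
with $c_0$ an absolute constant. So for large $n$ the Jacobian is at most one.

For $\epsilon>0$ let $\Pi_\epsilon$ be $\Pi$ followed by the radial map $tq\mapsto\max(t-\epsilon,0)\,q$. This map is locally Lipschitz and does not increase $n$-dimensional mass. Let $T$ be a compactly supported mod $2$ flat chain of finite mass with $\partial T=\partial(\mathcal C\cap B_R)$. Then $(\Pi_\epsilon)_\#(T-\mathcal C\cap B_R)$ is a compactly supported $n$-cycle in $\mathcal C$. It vanishes by the constancy theorem, as $\mathcal C\setminus P$ is connected and unbounded. Hence
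\[
\mathbf M(T)\geq\mathbf M\big((\Pi_\epsilon)_\#T\big)=\mathbf M(\mathcal C\cap B_{R-\epsilon}),
\]
and we let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The cone $\mathcal C$ is a smooth manifold with boundary away from its vertex, and it is not a half-space. Rounding the corner of $\mathcal C\cap B_1$ within $\mathcal C$ gives a compact area-minimizing hypersurface with smooth boundary, whose only singular point is the vertex. The last assertion follows from item (ii) of Theorem \ref{main}.
\end{proof}

\section{Self-shrinkers}\label{shrinkers}
\begin{proof}[Proof of Theorem \ref{shrinker}]
Fix $N$, and choose a sequence $d\to\infty$ along which $m$ and $\cJ$ are constant. In the coordinates $(x,h)$, the quotient surfaces of Section \ref{mainsection} are uniformly embedded and uniformly bounded in $C^{2,1/2}$ on compact sets. Outside a fixed annulus they consist of three graphs of at most linear growth.

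A subsequence therefore converges to a properly embedded surface in $\R^3$ with boundary the line $\{x_1=h=0\}$. The limit is minimal for $e^{-(|x|^2+h^2)/2}(dx^2+dh^2)$, so its dilation by $\sqrt2$ is a self-shrinker. No topology is lost in the limit. Thus it is non-orientable and has three ends, and by \eqref{betti} its genus is $2m+4|\cJ|-4$.
\end{proof}

\section{Questions}\label{questions}
Isolated boundary singularities of area-minimizing mod $2$ hypersurfaces occur for $n=3$ by \cite{GP}, and for all large $n$ by Corollary \ref{cor}. Our method says nothing about the dimensions in between.

\begin{question}
What is the least $n\geq4$ for which the cone over a smooth non-flat equatorial filling of $\Sph^n$ is area-minimizing mod $2$? Is there such a cone in $\R^5$?
\end{question}

The fillings of Theorem \ref{main} have nearly five times the volume of a hemisphere, which is unlikely to be optimal.

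\begin{question}
For $n\geq4$, what is the infimum of the volumes of smooth non-flat minimal equatorial fillings of $\Sph^n$?
\end{question}

\begin{thebibliography}{99}
\bibitem{BK} J. Bernstein and D. Ketover, \emph{Minimal equatorial fillings}, arXiv:2609.26701.
\bibitem{CD} P. Cannarsa and G. Da Prato, \emph{Infinite-dimensional elliptic equations with H\"older-continuous coefficients}, Adv. Differential Equations 1 (1996).
\bibitem{Co} C. Costa, \emph{Example of a complete minimal immersion in $\R^3$ of genus one and three embedded ends}, Bol. Soc. Brasil. Mat. 15 (1984).
\bibitem{F} H. Federer, \emph{Curvature measures}, Trans. Amer. Math. Soc. 93 (1959).
\bibitem{GP} M. Guaraco and D. Parise, \emph{White's cone over the M\"obius band is area-minimising}, arXiv:2609.24909.
\bibitem{HR} R. Hardt and H. Rosenberg, \emph{Open book structures and unicity of minimal submanifolds}, Ann. Inst. Fourier 40 (1990).
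\bibitem{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979).
\bibitem{HP} L. Hauswirth and F. Pacard, \emph{Higher genus Riemann minimal surfaces}, Invent. Math. 169 (2007).
\bibitem{HM} D. Hoffman and W. Meeks, \emph{A complete embedded minimal surface in $\R^3$ with genus one and three ends}, J. Differential Geom. 21 (1985).
\bibitem{HL} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. 5 (1971).
\bibitem{K} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017).
\bibitem{KM} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. 11 (2023).
\bibitem{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. 132 (2010).
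\bibitem{KZ} N. Kapouleas and J. Zou, \emph{Minimal hypersurfaces in $\Sph^4(1)$ by doubling the equatorial $\Sph^3$}, arXiv:2405.18283.
\bibitem{Law} G. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no. 446.
\bibitem{L} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970).
\bibitem{N1} S. Nayatani, \emph{Morse index of complete minimal surfaces}, in The Problem of Plateau, World Scientific, 1992.
\bibitem{N2} S. Nayatani, \emph{Morse index and Gauss maps of complete minimal surfaces in Euclidean 3-space}, Comment. Math. Helv. 68 (1993).
\bibitem{W} B. White, \emph{Mean curvature flow with boundary}, Ars Inveniendi Analytica (2021).
\bibitem{Wi} D. Wiygul, \emph{Minimal surfaces in the 3-sphere by stacking Clifford tori}, J. Differential Geom. 114 (2020).
\end{thebibliography}
\end{document}
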